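# Compressing large sets in synchronizing automata: a 7/48 bound for the Černý problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in a strongly connected synchronizing automaton with $n$ states, every set of at least $(1/2+\varepsilon)n$ states can be compressed by a word of length $o(n^2)$. Hence every synchronizing automaton has a word of rank at most $n/2$ and length $o(n^3)$, and a reset word of length at most $(7/48+o(1))n^3$. This lowers the leading coefficient in the Černý problem from $0.1654$ to $0.1458\ldots$. We also show that the triple rendezvous time and the compress-with-another threshold are $o(n^2)$. The coefficient $7/48$ was known to follow from the conjecture that avoiding words have linear length. We disprove that conjecture, and the linear conjecture for compressing a state with another, by binary automata that require $\Omega(n^{3/2})$ letters.

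## 1. Introduction

An *automaton* is a finite set $Q$ of $n$ states with a right action of the words over a finite alphabet. A word $w$

- *merges* states $p,q$ if $pw=qw$;
- *compresses* a set $S\subseteq Q$ if $|Sw|<|S|$;
- *avoids* a state $q$ if $q\notin Qw$.

The *rank* of $w$ is $|Qw|$. A word of rank 1 is a *reset word*, and an automaton that has one is *synchronizing*. An automaton is *strongly connected* if every state can be sent to every other state.

### Previous results

The Černý conjecture [2] states that every synchronizing automaton has a reset word of length at most $(n-1)^2$. It is known for special classes. For Eulerian automata, Kari [7] proved it by iterating a linear-algebra step. Szykuła and Vorel [15] showed that his bound for a single step is tight, so improvements require a subtler method. Here we treat arbitrary automata and analyse many linear-algebra steps together.

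All known general bounds are cubic. They rest on the following result.

**Pin–Frankl theorem [4, 9].** *In a synchronizing automaton, every set of $j\ge2$ states is compressed by a word of length at most $\binom{n-j+2}{2}$.*

Summing gives a reset word of length at most $(n^3-n)/6$. Szykuła [13] lowered the leading coefficient from $0.1666\ldots$ to about $0.1664$, and Shitov [11] lowered it to about $0.1654$. This is the record in the 2026 survey [14], which also discusses three related problems.

1. **Avoiding words.** It is conjectured that every state is avoided by a word of length at most $2n-2$ [8], and every proper subset of $k$ states by a word of length $O(kn)$ [3]. The best lower bound for an infinite family was $2n-3$ [3]. A linear upper bound would give reset words of length $\frac7{48}n^3+O(n^2)$ [14].
2. **Compressing a state with another.** It is conjectured that in a strongly connected synchronizing automaton, every state is merged with some other state by a word of length $O(n)$ [14]. The known bounds were $4n/3$ from below (a family due to Dżyga; see [16]) and $O(n^2)$ from above.
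3. **Triple rendezvous time.** This is the least length of a word sending some three distinct states to one state. The known upper bounds were quadratic [1, 5].

### New results

All upper bounds below are uniform over automata and alphabets.

**Theorem 1.** *For every $\varepsilon>0$ there is $n_0$ with the following property. In every strongly connected synchronizing automaton with $n\ge n_0$ states, every set of at least $(1/2+\varepsilon)n$ states is compressed by a word of length at most $\varepsilon n^2$.*

**Theorem 2.** *Every synchronizing automaton with $n\ge2$ states has a word of rank at most $n/2$ and length $o(n^3)$, and a reset word of length at most*
$$\left(\tfrac{7}{48}+o(1)\right)n^3 .$$

**Theorem 3.**

*(a) In a strongly connected synchronizing automaton with $n\ge2$ states, every state is merged with some other state by a word of length $o(n^2)$.*

*(b) The triple rendezvous time of a synchronizing automaton with $n\ge3$ states is $o(n^2)$.*

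**Theorem 4.** *Let $k\ge2$, $M\ge1$ and $n=10k^2+M+1$. There are strongly connected synchronizing automata $\mathcal A_+$ and $\mathcal A_-$, each with two letters, $n$ states and distinguished states $q_1,\dots,q_M$, such that:*

*(a) in $\mathcal A_+$, every word avoiding some $q_j$ has length at least $2k^3$;*

*(b) in $\mathcal A_-$, every word merging some $q_j$ with another state has length at least $2k^3$.*

With $M=1$, Theorem 4 gives lower bounds of order $n^{3/2}$ and refutes the conjectures in items 1 and 2. The bound $2n-2$ already fails for $k=11$, $n=1212$. Thus the previously proposed route to $7/48$ cannot work. With $M$ close to $n$, part (b) shows that for fixed $\varepsilon<1/2$, the length in Theorem 1 cannot be replaced by $o(n^{3/2})$.

We do not obtain a subcubic bound for reset words. Our proof of Theorem 1 uses compactness and the regularity lemma, and we give no explicit rates for the $o(\cdot)$ terms.

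### Outline

Suppose that a set of more than half the states cannot be compressed for a quadratic number of steps. We first find a short word $z$ whose image contains few quickly mergeable pairs. A Ruzsa–Szemerédi argument then shows that a word of quadratic length containing $z$ frequently cannot bring linearly many disjoint distant pairs close to merging. So incompressible sets remain almost uncompressed long enough for a random word to mix the states. Finally, Hajnal's lemma supplies two incompressible sets of different sizes whose images remain statistically distinguishable. This contradicts mixing.

## 2. Incompressible sets as independent sets

Fix a synchronizing automaton with $n\ge2$ states. Let $h(p,q)$ be the least length of a word merging $p$ and $q$, so $h(p,p)=0$. For every word $w$,
$$h(p,q)\le |w|+h(pw,qw). \tag{1}$$

For real $t\ge0$, let $G_t$ be the graph on $Q$ in which distinct $p,q$ are adjacent if $h(p,q)\le t$. Let $\alpha(t)$ be its independence number, a nonincreasing function of $t$.

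A set is independent in $G_t$ exactly when no word of length at most $t$ compresses it. By (1), if $S$ is independent in $G_t$ and $|w|\le t$, then $|Sw|=|S|$ and $Sw$ is independent in $G_{t-|w|}$.

The first lemma is Hajnal's [6], with an error term.

**Lemma 5.** *Let a graph have $n$ vertices and independence number $\alpha$. If $I_1,\dots,I_s$ are independent sets of size at least $\alpha-\Delta$, then*
$$|I_1\cap\dots\cap I_s|\ge 2\alpha-n-(s+1)\Delta .$$

*Proof.* Let $X_j$ and $Y_j$ be the intersection and the union of $I_1,\dots,I_j$. No edge joins $X_j$ to $Y_j$, so $X_j\cup(I_{j+1}\cap Y_j)$ is independent. Hence
$$|X_j|+|I_{j+1}\cap Y_j|-|X_{j+1}|\le\alpha .$$
Since $|Y_{j+1}|=|Y_j|+|I_{j+1}|-|I_{j+1}\cap Y_j|$, we get
$$|X_{j+1}|+|Y_{j+1}|\ge|X_j|+|Y_j|-\Delta.$$
Now use $|X_1|+|Y_1|\ge2\alpha-2\Delta$ and $|Y_s|\le n$. ∎

We combine this with the linear algebra behind Szykuła's avoid-or-compress lemma [13].

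**Lemma 6.** *If $t\ge0$ and $\alpha(t+n)>n/2$, then $\alpha(t)\ge\alpha(t+n)+1$.*

*Proof.* Suppose that $\alpha(t)=\alpha(t+n)$, and let $S$ be a maximum independent set of $G_{t+n}$. Every word $w$ with $|w|\le n$ is injective on $S$, and $Sw$ is a maximum independent set of $G_t$. By Lemma 5 with $\Delta=0$, all these sets $Sw$ contain a common state $q$.

Define $x_w\in\mathbb R^Q$ by $x_w(p)=|\{s\in S:sw=p\}|$, and let $L_j$ be the span of the $x_w$ with $|w|\le j$. For each letter $a$, the vector $x_{wa}$ is a linear function of $x_w$. So the chain $L_0\subseteq L_1\subseteq\cdots$ is constant from its first repetition on, and $L_n$ contains every $x_w$.

The functional $x\mapsto |S|\,x(q)-\sum_p x(p)$ vanishes on $L_n$. Hence $x_w(q)=1$ for all words $w$. But for a reset word, $x_w(q)$ is $0$ or $|S|\ge2$, a contradiction. ∎

## 3. Proof of Theorem 1

Suppose the theorem fails for some $\varepsilon>0$. Then there is a sequence of strongly connected synchronizing automata with $n\to\infty$ and
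$$\alpha(\varepsilon n^2)\ge(1/2+\varepsilon)n.$$
All limits and asymptotic notation in this section refer to this sequence.

By Helly's selection theorem, a sequence of monotone functions $(0,\infty)\to[0,1]$ has a pointwise convergent subsequence. The limit is monotone, so it has at most countably many discontinuities. We pass to such a subsequence for each of the four limit functions $\bar\alpha,r,D,\mu$ defined below.

Put $\bar\alpha(\tau)=\lim\alpha(\tau n^2)/n$. Iterating Lemma 6 gives
$$\bar\alpha(\tau)\ge\tfrac12+\varepsilon
\quad\text{and}\quad
\bar\alpha(\sigma)\ge\bar\alpha(\tau)+\tau-\sigma
\qquad(0<\sigma<\tau\le\varepsilon). \tag{2}$$

### 3.1. An image with few quickly mergeable pairs

Let $r_n(\tau)\,n$ be the least rank of a word of length at most $\tau n^2$. Put
$$r(\tau)=\lim r_n(\tau),\qquad r_0=\lim_{\tau\downarrow0}r(\tau),\qquad \lambda(\tau)=r_0-r(\tau).$$
Then $\lambda(\tau)\to0$ as $\tau\downarrow0$.

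If $\tau_n\to0$ slowly enough, then $r_n(\tau_n)\to r_0$. We can therefore fix, in each automaton, a word $z$ whose image $P=Qz$ satisfies
$$|z|=o(n^2),\qquad |P|=(r_0+o(1))n .$$

**Lemma 7.** *There is a constant $\tau_0\in(0,\varepsilon)$ such that the subgraph of $G_{\tau_0n^2}$ induced on $P$ has maximum degree $o(n)$.*

*Proof.* Apply $z$ to a maximum independent set of $G_{\varepsilon n^2}$. For large $n$ this gives a set $S\subseteq P$ with $|S|\ge n/2$ that is independent in $G_{\varepsilon n^2/2}$. Define
$$N_\tau(p)=\{y\in P:h(p,y)\le\tau n^2\}\quad(p\in P),\qquad B_\tau=\bigcup_{x\in S}N_\tau(x),$$
and the nondecreasing functions
$$D(\tau)=\lim\frac{\max_{p\in P}|N_\tau(p)|}{n},\qquad \mu(\tau)=\lim\frac{|B_\tau|}{n}.$$

*Claim.* Fix $0<2\sigma<\tau$. Uniformly over all $x,y\in P$ with $h(x,y)\le\sigma n^2$, including $x=y$,
$$|N_\tau(x)\cap N_\tau(y)|\ge\big(D(\tau-2\sigma)-\lambda(2\sigma)-o(1)\big)n. \tag{3}$$

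To prove this, choose $p\in P$ maximizing $|N_{\tau-2\sigma}(p)|$. Let $u$ merge $x$ and $y$, with $|u|\le\sigma n^2$. Since $p\in Qz$ and the automaton is strongly connected, there is a word $v$ with $|v|<n$ and $xuvz=p$.

Put $f=uvz$. Then $xf=yf=p$, and $|zf|\le2\sigma n^2$ for large $n$. The set $Pf=Qzf$ lies in $P$ and has at least $r_n(2\sigma)n$ elements. So it misses at most $(\lambda(2\sigma)+o(1))n$ elements of $P$. By (1), every $y'\in P$ with $y'f\in N_{\tau-2\sigma}(p)$ lies in $N_\tau(x)\cap N_\tau(y)$. This proves (3).

Now choose a continuity point $\tau\in(0,\varepsilon/2)$ of $D$, so small that $\mu(\tau)-\mu(\sigma)\le1/8$ for all $0<\sigma<\tau$. We show that $D(\tau)=0$, so that $\tau_0=\tau$ works.

Suppose that $d=D(\tau)>0$. Choose $\sigma\in(0,\tau/2)$ with
$$D(\tau-2\sigma)-\lambda(2\sigma)\ge 7d/8 .$$
Let $E$ be the number of pairs $(x,y)\in S\times P$ with $h(x,y)\le\tau n^2$. By (3) with $x=y$,
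$$E\ge(7d/16-o(1))n^2 .$$

We bound $E$ from above by considering each $y\in P$.

- If $y\in B_\sigma$, take $x\in S$ with $h(x,y)\le\sigma n^2$. Independence gives $S\cap N_\tau(x)=\{x\}$. Hence, by (3),
$$|S\cap N_\tau(y)|\le1+|N_\tau(y)\setminus N_\tau(x)|\le(d/8+o(1))n .$$
- There are at most $(1/8+o(1))n$ states $y\in B_\tau\setminus B_\sigma$. Each contributes at most $(d+o(1))n$.
- States outside $B_\tau$ contribute nothing.

Thus $E\le(d/4+o(1))n^2$, a contradiction. ∎

### 3.2. Distant pairs cannot approach in parallel

Put $\ell=\lfloor|z|/n\rfloor+1$, so that $|z|\le\ell n=o(n^2)$. Call a word *admissible* if it has the form
$$zu_1zu_2\cdots zu_m\qquad\text{with all }|u_i|\le\ell n .$$

We use Szemerédi's regularity lemma. A pair $(U,V)$ of disjoint vertex sets is *$\eta$-regular* if, whenever $U'\subseteq U$ and $V'\subseteq V$ satisfy $|U'|\ge\eta|U|$ and $|V'|\ge\eta|V|$, the edge densities of $(U',V')$ and $(U,V)$ differ by at most $\eta$.

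**Regularity lemma [12].** *For every $\eta\in(0,1)$ there is $K$ such that every graph with at least $K$ vertices has a partition into $m$ parts, where $1/\eta\le m\le K$, the part sizes differ by at most one, and all but at most $\eta m^2$ pairs of parts are $\eta$-regular.*

The last part of the next proof adapts the induced-matching argument of Ruzsa and Szemerédi [10]. It is essential that $C$ may be arbitrarily large.

**Lemma 8.** *Fix $0<\tau'<\tau<\tau_0$ and $C,\gamma>0$. The following holds for all large $n$. If $I$ is independent in $G_{\tau n^2}$ and $W$ is admissible with $|W|\le Cn^2$, then there is $I'\subseteq I$ with $|I\setminus I'|\le\gamma n$ such that*
$$h(xW,yW)>\tau'n^2\qquad\text{for all distinct }x,y\in I'.$$

*Proof.* Let $H=G_{\tau n^2}$. Let $W_t$ be the prefix of $W$ of length $t$, and put $Y_t=QW_t$.

*The images are sparse.* If $t\ge|z|$, then $W_t$ ends with $zu$ for some $u$ with $|u|\le2\ell n$. Hence $Y_t\subseteq Pu$. Choose a preimage in $P$ under $u$ for each element of $Y_t$. For large $n$ we have $\tau n^2+2\ell n\le\tau_0n^2$, so by (1) this embeds $H[Y_t]$ into $G_{\tau_0n^2}[P]$. By Lemma 7,
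$$H[Y_t]\text{ has }o(n^2)\text{ edges, uniformly in }W\text{ and }t\ge|z|. \tag{4}$$

*Construction of $I'$.* Start with $I$ and consider the times $t=0,1,\dots,|W|$ in order. At time $t$, as long as two distinct remaining elements $x,y$ satisfy $h(xW_t,yW_t)\le\tau'n^2$, delete such a pair. The final set $I'$ satisfies the required inequality. Also, $W_t$ is injective on the elements that remain after the deletions at time $t$.

Suppose that more than $\gamma n/2$ pairs are deleted. We contradict (4).

*Records.* Let $\{x,y\}$ be deleted at time $s$. The integer $h(xW_t,yW_t)$ exceeds $\tau n^2$ at $t=0$ and is at most $\tau'n^2$ at $t=s$. By (1), it drops by at most one in each step. So for every integer $j$ with
$$\tau'n^2<j\le\tau n^2-|z|$$
we can choose a time $t<s$ at which it equals $j$. Necessarily $t>|z|$. For this pair and this $j$, make one *record*, consisting of the time $t$ and the edge $\{xW_t,yW_t\}$ of $H[Y_t]$.

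For large $n$ there are at least $\theta n^3$ records, where $\theta=\gamma(\tau-\tau')/4$. They have two properties.

- Each edge occurs in at most $n$ records. Indeed, the edge determines $j$, so it occurs at most once for each deleted pair.
- The edges recorded at a given time $t$ are pairwise disjoint. Indeed, they come from disjoint pairs, all of which remain after time $t$.

*Regularity.* Fix $\eta\in(0,1)$ with $(7+C)\eta<\theta$, and apply the regularity lemma to $H$. Each of the $m\le K$ parts has size between $n/(2m)$ and $2n/m$.

Call an edge *bad* if it lies inside a part, in an irregular pair, or in a pair of density less than $2\eta$. There are at most $2\eta n^2+4\eta n^2+\eta n^2$ bad edges. So at most $7\eta n^3$ records have a bad edge.

Call a part $U$ *thin at time $t$* if $|U\cap Y_t|<\eta|U|$. The thin parts contain at most $\eta n$ elements of $Y_t$. By disjointness, at most $\eta n$ records with time $t$ meet a thin part. Over all times, this accounts for at most $C\eta n^3$ records.

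Some record is of neither kind. Let $t$ be its time. Its edge joins two parts that are not thin at time $t$ and that form an $\eta$-regular pair of density at least $2\eta$. By regularity, $H[Y_t]$ has at least $\eta\,(\eta n/(2K))^2$ edges. Since $\eta$ and $K$ are constants, this contradicts (4). ∎

Because $\gamma$ is arbitrary, we may write $|I\setminus I'|=o(n)$ in Lemma 8, uniformly in $I$ and $W$.

### 3.3. Mixing

Choose constants in the following order.

1. Let $\tau\in(0,\tau_0)$ be a continuity point of $\bar\alpha$.
2. By (2), $\bar\alpha(\tau/2)>\bar\alpha(\tau)$. Choose $\eta\in(0,1)$ so that
$$\kappa=\frac{1-\eta}{\bar\alpha(\tau)}-\frac1{\bar\alpha(\tau/2)}>0 .$$
3. Choose a positive integer $s$ with $(1-\eta)^s\le\varepsilon/2$.
4. Choose $\tau'\in(0,\tau)$ with $(s+1)\big(\bar\alpha(\tau')-\bar\alpha(\tau)\big)\le\varepsilon/2$.
5. Choose $C>0$ with $e^{-C}<\varepsilon\kappa/2$.

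For all $p,q\in Q$, fix a word $v_{pq}$ of length less than $n$ sending $p$ to $q$. A *random step* is the word $v_{pq}$ for a uniformly random pair $(p,q)$. Let
$$W=zu_1\cdots zu_m,\qquad m=\lceil Cn/\ell\rceil,$$
where each $u_i$ consists of $\ell$ random steps and all steps are independent. Every outcome $W$ is admissible and, for large $n$, has length at most $3Cn^2$.

Let $I$ and $J$ be maximum independent sets of $G_{\tau n^2}$ and $G_{\tau n^2/2}$, respectively. Choose $x\in I$ and $y\in J$ uniformly, independently of $W$.

**The distributions of $xW$ and $yW$ are close.** This is Doeblin's argument. Every entry of the transition matrix of a random step is at least $n^{-2}$. So the matrix equals $\frac1nU+(1-\frac1n)R$, where all entries of $U$ are $1/n$ and $R$ is stochastic. A random step therefore multiplies the total variation distance between two distributions by at most $1-1/n$. Applying $z$ does not increase this distance. Since $W$ contains at least $Cn$ random steps, every fixed $A\subseteq Q$ satisfies
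$$\big|\Pr(xW\in A)-\Pr(yW\in A)\big|\le e^{-C}. \tag{5}$$

**A set that distinguishes them.** Take $s$ independent copies $W^{(1)},\dots,W^{(s)}$ of $W$. By Lemma 8, each $IW^{(i)}$ contains an independent set of $G_{\tau'n^2}$ of size at least $(\bar\alpha(\tau)-o(1))n$. Lemma 5, inequality (2) and the choice of $\tau'$ give, for every outcome,
$$\Big|\bigcap_{i=1}^s IW^{(i)}\Big|\ge\big(2\bar\alpha(\tau')-1-\varepsilon/2-o(1)\big)n\ge(3\varepsilon/2-o(1))n .$$
Put $\pi(q)=\Pr(q\in IW)$. Taking expectations,
$$\sum_{q\in Q}\pi(q)^s\ge(3\varepsilon/2-o(1))n .$$
Let $A=\{q:\pi(q)\ge1-\eta\}$. States outside $A$ contribute at most $\varepsilon n/2$ to this sum, so $|A|\ge(\varepsilon-o(1))n$. Moreover,
$$\Pr(xW\in A)\ge\frac{\mathbb E\,|IW\cap A|}{|I|}\ge\frac{(1-\eta)|A|}{|I|}.$$

On the other hand, apply Lemma 8 to $J$ with parameters $\tau/4<\tau/2$. Every outcome $W$ is injective on a subset of $J$ that omits only $o(n)$ elements. Hence
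$$\Pr(yW\in A)\le\frac{|A|+o(n)}{|J|}.$$

The two probabilities differ by at least $\kappa|A|/n-o(1)\ge\varepsilon\kappa-o(1)$. This contradicts (5) and the choice of $C$. Theorem 1 is proved. ∎

## 4. Consequences

In a synchronizing automaton, let $Q_0$ be the set of states reachable from every state. It is nonempty and closed under all letters. The restriction to $Q_0$ is strongly connected and synchronizing.

### Proof of Theorem 2

Sending the states into $Q_0$ one at a time takes at most $n^2$ letters. So it suffices to treat strongly connected automata.

Fix $\varepsilon\in(0,1/2)$ and let $n$ be large. Starting from $Q$, apply Theorem 1 repeatedly until the image has size $r<(1/2+\varepsilon)n$. This uses at most $\varepsilon n^3$ letters.

At most $\varepsilon n+1$ further compressions, each of length at most $n^2$, reach rank at most $n/2$. Since $\varepsilon$ is arbitrary, the first assertion follows.

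By the Pin–Frankl theorem, a set of size $r$ is sent to a single state by a word of length at most
$$\sum_{j=2}^{r}\binom{n-j+2}{2}=\binom{n+1}{3}-\binom{n-r+2}{3}\le\frac{1-(1/2-\varepsilon)^3}{6}\,n^3+O(n^2).$$
Adding $\varepsilon n^3$ and letting $\varepsilon\to0$ gives the coefficient $(1-1/8)/6=7/48$. ∎

### Proof of Theorem 3

Both parts follow from one lemma.

**Lemma 9.** *In a strongly connected synchronizing automaton, let $c$ be a letter or the empty word, with $|Qc|\ge2$. Then every $s\in Qc$ is merged with another state of $Qc$ by a word of length $o(n^2)$.*

*Proof.* Add new states $d_1,\dots,d_{2n}$, fixed by all old letters. Add a new letter $e$ with $d_ie=d_{i+1}$ for $i<2n$ and $d_{2n}e=s$. For $x\in Q$, put
$$xe=\begin{cases}xc&\text{if }xc\ne s,\\ d_1&\text{if }xc=s.\end{cases}$$
The new automaton is strongly connected.

To see that it is synchronizing, it suffices to bring any two states into $Q$. A power of $e$ brings one of them into $Q$. While the other is a new state, use old letters to move the first to some $x$ with $xc\ne s$, and then apply $e$. The first stays in $Q$ and the second advances towards $s$.

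The new states form two thirds of all states. By Theorem 1, two of them are merged by a word $w$ of length $o(n^2)$. We may assume that they merge only at the last letter. No letter merges a new state with another state, so both trajectories are in $Q$ just before the last letter.

Consider the last earlier moment at which one trajectory is at a new state. The next letter is $e$. After it, one trajectory is at $s$ and the other is in $Qc\setminus\{s\}$. From then on, each occurrence of $e$ before the last letter acts on both as $c$ does. Also, $xe=ye$ implies $xc=yc$ for $x,y\in Q$. So replacing $e$ by $c$ in the remaining suffix of $w$ gives the required word. ∎

Part (a) is the case in which $c$ is empty.

For part (b), suppose first that $|Q_0|\le2$. Send three states into $Q_0$ with fewer than $3n$ letters, and merge them with at most one more.

Otherwise, restrict the automaton to $Q_0$. Take a letter $c$ and distinct states $p,p'$ with $pc=p'c=s$. If $c$ has rank 1, we are done. If not, Lemma 9 gives a word $u$ of length $o(n^2)$ merging $s$ with some $p''c\ne s$. Then $cu$ sends the three distinct states $p,p',p''$ to one state. ∎

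## 5. Proof of Theorem 4

The automata contain a circle of $g=2k^2$ states. The circle can be rotated quickly, but stretching or shrinking it takes more than $g$ letters. Each such operation changes distances of at most $k$ by at most one. We arrange that $k$ operations are needed.

### 5.1. Construction

The states of $\mathcal A_\pm$ are
$$c_0,\dots,c_{3g-1},\qquad t_0,\dots,t_{2g},\qquad q_1,\dots,q_M .$$
There are $5g+1+M=n$ of them. Define
$$\psi_\pm(i)=\begin{cases}i&\text{if }0\le i<2g,\\ i\pm\lfloor(i-2g)/k\rfloor&\text{if }2g\le i<3g,\end{cases}$$
and the sets of *exit positions*
$$E_+=\{3g-k,\dots,3g-1\},\qquad E_-=\{3g-1\}.$$

The letter $a$ acts by
$$c_i\mapsto c_{i+1}\ \ (i<3g-1),\qquad c_{3g-1}\mapsto c_{2g},\qquad t_i\mapsto t_{i+1}\ \ (i<2g),$$
and fixes $t_{2g}$ and every $q_j$.

The letter $b$ acts by
$$q_j\mapsto q_{j+1}\ \ (j<M),\qquad q_M\mapsto t_0,\qquad t_i\mapsto q_1\ \ (i<2g),\qquad t_{2g}\mapsto c_{g-k},$$
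$$c_i\mapsto q_1\ \ (i\in E_\pm),\qquad c_i\mapsto c_{\psi_\pm(i)\bmod g}\ \ (i\notin E_\pm).$$

Let $Z=\{c_0,\dots,c_{g-1}\}$, viewed as a circle. Put $\Lambda=\{q_1,\dots,q_M,t_0\}$ and $B=Z\cup\Lambda$. Then $Qb\subseteq B$.

A *round* is a word $a^sb$ with $s\ge0$. It is *long* if $s>g$ and *short* otherwise. Every word is a product of rounds followed by a power of $a$. A word containing $k$ long rounds has length at least $kg=2k^3$.

The following facts are immediate from the definitions.

- **(F1)** The word $a^s$ sends $c_x\in Z$ to $c_i$, where $i\equiv x+s\pmod g$ and $s'\le i<s'+g$, with $s'=\min(s,2g)$. We call $i$ its *position*. The word $a^s$ is injective on $B$.
- **(F2)** If $s<2g$, then $a^sb$ permutes $\Lambda$ cyclically. If $s\ge2g$, it acts in the same way on the $q_j$ but sends $t_0$ to $c_{g-k}$.
- **(F3)** A short round $a^sb$ rotates $Z$ by $s$.

**Strong connectivity.** Rotations connect the states of $Z$. From $Z$ we reach every $c_i$, then $q_1$, then every $q_j$ and $t_i$. Conversely, every $c_i$ leads to $c_{3g-1}$ and then to $q_1$. Every $q_j$ and $t_i$ leads to $t_{2g}$ and then to $Z$.

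**Synchronization.** For $s=g+k+1$, the positions in (F1) are $g+k+1,\dots,2g+k$. None is an exit position, and $\psi_\pm$ changes only the last one, by $\pm1$. Combining this round with rotations, we can move any chosen state of $Z$ one step in the direction $\pm$ while fixing the other states of $Z$. So any two states of $Z$ can be merged.

It remains to bring any two states into $Z$. After $b$, both are in $B$. If one is in $\Lambda$, bring it to $t_0$ by a power of $b$, which fixes $Z$. Then apply a round with $2g\le s<3g$, which sends it into $Z$. If the other state is in $Z$, choose $s$ so that its position is not an exit position. Doing this at most twice puts both states in $Z$.

### 5.2. Avoiding words in $\mathcal A_+$

Call a subset of $Z$ *$d$-dense* if it meets every $d$ consecutive states of the circle.

**Claim.** *Let $\Lambda\subseteq Y\subseteq B$, and let $Y\cap Z$ be $d$-dense, where $1\le d\le k$. Then for every $s$, the set $Ya^sb$ contains $\Lambda$, and its intersection with $Z$ is $(d+1)$-dense.*

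*Proof.* Let $i_1<\dots<i_m$ be the positions of the states of $Y\cap Z$ after $a^s$. By (F1),
$$i_{j+1}-i_j\le d,\qquad i_m-i_1\ge g-d,\qquad i_1\le2g+d-1 .$$

By (F2), $Ya^sb$ contains $\Lambda\setminus\{q_1\}$, and it contains $q_1$ if $s<2g$. If $s\ge2g$, one of the $k$ consecutive exit positions is occupied, so it again contains $q_1$.

Let $i_1,\dots,i_l$ be the positions outside $E_+$; the bound on $i_1$ shows that $l\ge1$. The numbers $\psi_+(i_1),\dots,\psi_+(i_l)$ increase in steps of at most $d+1$. So their residues modulo $g$ are $(d+1)$-dense, provided that
$$\psi_+(i_l)-\psi_+(i_1)\ge g-d-1 .$$

If $l=m$, the left side is at least $i_m-i_1\ge g-d$.

If $l<m$, then $i_l\ge3g-k-d\ge3g-2k$, and hence
$$\psi_+(i_l)\ge(3g-k-d)+(2k-2).$$
Also $\psi_+(i_1)=i_1\le2g+d-1$. The difference is at least $g+k-2d-1\ge g-d-1$. ∎

Start with $Y=B$ and $d=1$. Short rounds permute $\Lambda$ and rotate $Z$, so they preserve the hypothesis of the claim with the same $d$. By the claim, the image of $B$ under any product of rounds with at most $k$ long rounds contains $\Lambda$. A final power of $a$ fixes every $q_j$. So a word avoiding some $q_j$ has more than $k$ long rounds. This proves (a).

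### 5.3. Merging words in $\mathcal A_-$

Define the *separation* of $x,y\in B$ as follows. It is $0$ if $x=y$. It is the minimum of $k$ and their cyclic distance if both lie in $Z$. It is $k$ in all other cases. Short rounds preserve separation.

**Claim.** *Every round lowers the separation by at most one.*

*Proof.* Consider the round $a^sb$ and distinct $x,y\in B$.

If $s<2g$, the round permutes $\Lambda$ and maps $Z$ into $Z$.

If $s\ge2g$, exactly one state of $Z$ goes to $q_1$, and $t_0$ goes to $c_{g-k}$. The other states of $Z$ go into $\{c_0,\dots,c_{g-2k}\}$, because $\psi_-$ is nondecreasing and $\psi_-(3g-1)=3g-2k$. All these states are at cyclic distance at least $k$ from $c_{g-k}$.

In both cases, each state of $\Lambda$ has exactly one preimage in $B$. So the new separation is $k$ unless $x$, $y$ and both their images lie in $Z$.

In that remaining case, let $i<j$ be their positions. Put $d=j-i$ and $d'=\psi_-(j)-\psi_-(i)$. Then
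$$d-\lceil d/k\rceil\le d'\le d .$$
The old and new cyclic distances are $\min(d,g-d)$ and $\min(d',g-d')$. We have $g-d'\ge g-d$. The function $d-\lceil d/k\rceil$ is nondecreasing on the positive integers and equals $d-1$ for $d\le k$. Hence $d'\ge\min(d,k)-1$, and the claim follows. ∎

Let $w$ merge $q_j$ with another state of $Q$. Neither letter merges $q_j$ with another state, and $a$ fixes $q_j$. So $w$ contains a round, and after the first round the two images are distinct states of $B$, one of them in $\Lambda$. Their separation is $k$.

By (F1), the final power of $a$ cannot merge distinct states of $B$. So the rounds of $w$ must lower the separation to $0$, which takes at least $k$ long rounds. This proves (b). ∎

## 6. Open questions

If Theorem 1 held for all sets of at least $\varepsilon n$ states, every synchronizing automaton would have a reset word of length $o(n^3)$. Our threshold $1/2$ comes from Lemma 5, which gives nothing for independent sets of size at most $n/2$.

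The worst-case length in Theorem 1 and in Theorem 3(a) now lies between $\Omega(n^{3/2})$ and $o(n^2)$. For avoiding words it lies between $\Omega(n^{3/2})$ and the bound $O(n^2)$ of [13]. We do not know the true order in any of these cases.
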